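# The Kosterlitz–Thouless transition of inverse-square percolation, Ising and Potts chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the critical behaviour of the one-dimensional random-cluster model with $1/n^2$ interaction. We prove the universal jump $\beta_c\theta_c^2=1$, a cusp of the order parameter with Cardy's exponent $\nu=2/(q+2)$, and the essential singularity $\log\chi\sim\mathrm{const}\cdot(\beta_c-\beta)^{-\nu}$, with a universal relation between the two amplitudes. For Bernoulli percolation and the Ising model no large or small parameter is needed. For every other real $q\ge1$ the results hold when the nearest-neighbour coupling is large.

## 1. Introduction

Fix a real $q\ge1$ and couplings $J_n\ge0$, with $J_1>0$ and $J_n=n^{-2}$ for all large $n$. The random-cluster measure $\phi$ gives a set $\omega$ of open edges the weight
$$q^{\#\text{clusters}}\prod_{xy\in\omega}(e^{K_{xy}}-1),\qquad K_{xy}=\beta J_{|x-y|},\quad x,y\in\mathbb Z .$$
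For $q=1$ this is Bernoulli percolation. For $q=2$ it is the Ising model with pair couplings $K_{xy}/2$, and for integer $q$ it is the Potts model.

Let $\vartheta_R$ be the probability that $0$ is connected to the complement of $B_R=[-R,R]$ when that complement is wired. Put
$$\theta(\beta)=\inf_R\vartheta_R,\qquad \beta_c=\inf\{\beta:\theta(\beta)>0\},\qquad \theta_c=\theta(\beta_c).$$
Let $\chi(\beta)$ be the mean size of the cluster of $0$ in the free infinite-volume measure. A field $h$ joins each site to a ghost vertex $\mathfrak g$ with coupling $h$. We write $\theta(\beta,h)$ for the probability of $0\leftrightarrow\mathfrak g$ in the limit of free intervals.

**Previous results.** It is known that $0<\beta_c<\infty$ [FS, NS, ACCN] and that
$$\beta_c\theta_c^2\ge1 \tag{1}$$
[AN, ACCN, DGT]. Imbrie and Newman [IN] proved that $\beta_c\to1$ as $J_1\to\infty$, and asked whether (1) is an equality. Nonrigorous renormalization predicts a Kosterlitz–Thouless singularity with exponent $1/2$ for the Ising model [AYH, K] and $2/(q+2)$ in general [C].

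For the Ising model, Bhattacharya recently proved equality in (1) [B1], and then parts (b) and (d) below [B2]. For $\chi$, the paper [B2] obtains lower bounds and leaves the upper bound open. To my knowledge, none of (a)–(d) was known for any $q\ne2$.

**Theorem 1.** *Suppose that either*

*(i) $q\in\{1,2\}$, or*

*(ii) $q\ge1$ is arbitrary and $J_1$ exceeds a constant depending on $q$ and $(J_n)_{n\ge2}$.*

*Let $\nu=2/(q+2)$. There is $c_J\in(0,\infty)$ such that, as $t\downarrow0$ and $h\downarrow0$,*

$$\begin{aligned}
&\text{(a)}\quad \beta_c\theta_c^2=1,\\
&\text{(b)}\quad \theta(\beta_c+t)-\theta_c\sim\tfrac12\theta_c\,c_J\,t^{\nu},\\
&\text{(c)}\quad \log\chi(\beta_c-t)\sim\frac{\pi}{c_J\sin\pi\nu}\,t^{-\nu},\\
&\text{(d)}\quad \theta(\beta_c,h)-\theta_c\sim\frac{q\,\theta_c}{4\log(1/h)} .
\end{aligned}$$

For percolation, the Aizenman–Newman inequality is therefore an equality and the exponent is $2/3$. By Karamata's Tauberian theorem, (d) also gives $\mathbb P_{\beta_c}(n<|C_0|<\infty)\sim\theta_c/(4\log n)$. For the Ising chain, (c) is the Kosterlitz–Thouless essential singularity. I have not removed the condition on $J_1$ for other $q$. The assumption $q\in\{1,2\}$ is used only to prove (5).

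The proof constructs an exact, analytic renormalization map on random partitions, valid for all real $q\ge1$. It combines polymer renormalization in the spirit of [BY] with the block decomposition of the fast multipole method [GR]. A different map, based on Gaussian fields, is used for the Ising model in [B2].

Below, "whp" means with probability tending to one.

## 2. Comparison inequalities

We use FKG, monotonicity in couplings and boundary conditions, and the domain Markov property [G]. Given all other edges, $e$ is open with probability $p_e=1-e^{-K_e}$ if its ends are connected. Otherwise it is open with probability $p_e/(p_e+q(1-p_e))\ge p_e/q$.

Call a site *$R$-connected* if an open path joins it to a site at distance greater than $R$. If $x_1,\dots,x_n$ have mutual distances at least $d\ge4R$, and their $R$-balls contain no wired site, then
$$\phi(\text{all }x_i\text{ are $R$-connected})\le\vartheta_R^n+C_nR^2/d^2. \tag{2}$$
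Indeed, apart from edges joining two of the balls, the events depend on disjoint sets of edges. Taking high moments gives the **density bound**: in an interval of length $N\to\infty$ with $o(N)$ wired sites, whp at most $(\vartheta_R+o(1))N$ sites are $R$-connected.

For a partition $\pi$, let $\delta_{xy}\pi=\pi$ if $x,y$ share a class. Otherwise let $\delta_{xy}\pi$ be $q^{-1}$ times the partition in which their classes are merged. Up to normalization, adding an edge acts on the law of the cluster partition by $\exp(K_{xy}(\delta_{xy}-1/q))$. This operator never decreases total mass.

Let $\mathcal Z$ be the mass obtained by applying all these operators to the discrete partition. Put $F=\frac q{q-1}\log\mathcal Z$, understood as a limit when $q=1$. For an increasing connectivity event $E$, differentiation gives
$$\frac{\partial F}{\partial K_{xy}}=\phi(x\leftrightarrow y),\qquad
\frac{\partial\phi(E)}{\partial K_{xy}}=\Big(1-\frac1q\Big)\mathrm{Cov}(1_E,1_{x\leftrightarrow y})+\frac1q\phi(\omega\notin E,\ \omega\cup xy\in E). \tag{3}$$

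**Lemma 2.** *(a) Delete any set of edges longer than $L$, where $L$ is large. Let $\theta'(h)$ be the resulting probability that a given site is connected to $\mathfrak g$. Then $\theta'(h)\le\theta(\beta,h)\le\theta'(h+2\beta/L)$.*

*(b) $\vartheta_R\le\theta(\beta,h)+C\log R/(hR)$, and $\theta(\beta,h)\downarrow\theta(\beta)$ as $h\downarrow0$.*

*Proof.* (a) Work in finite volume. Let $\mathcal C$ be the cluster of $\mathfrak g$ and $E=\{0\in\mathcal C\}$. Given $\mathcal C$, the mean of $1_{x\leftrightarrow\mathfrak g}+1_{y\leftrightarrow\mathfrak g}-1_{x\leftrightarrow y}$ is $1$ if $\mathcal C$ contains $x$ or $y$, and $-\phi^{\rm free}_{\mathcal C^c}(x\leftrightarrow y)$ otherwise. This is increasing in $\mathcal C$, so its covariance with $1_E$ is nonnegative. Also, if adding $xy$ creates $E$, then so does adding $x\mathfrak g$ or $y\mathfrak g$. By (3),
$$\partial_{K_{xy}}\phi(E)\le(\partial_{K_{x\mathfrak g}}+\partial_{K_{y\mathfrak g}})\phi(E).$$
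Replacing each deleted edge by two ghost edges therefore increases $\phi(E)$. It adds at most $2\beta/L$ to the field at each site. The other inequality is monotonicity.

(b) Identify the exterior of $[1,R]$ with $\mathfrak g$. Turning on the field then raises $F$ by at least $hR\vartheta_R$. With free boundary it raises $F$ by at most $hR\,\theta(\beta,h)$. The boundary edges change $F$ by $O(\log R)$, which proves the inequality. The limit follows because $\theta(\beta,h)\le\vartheta_R+O(hR)$. ∎

Call an interval of $7r$ sites *blocked* if no open path inside it, with steps at most $r$, joins its first $r$ sites to its last $r$ sites. Let $b(r)>0$ be the probability of this event with wired exterior. The next proof begins with a quantitative form of the recursion in [DGT].

**Lemma 3.** *Assume $\beta_c\theta_c^2=1$.*

*(a) $b(r)\ge r^{-o(1)}$, uniformly in $\beta\le\beta_c$.*

*(b) For $\delta,\epsilon>0$ there is $C$ with the following property. If $R\ge C$, $\beta_c/2\le\beta<\beta'\le\beta_c$ and $\beta'\vartheta_R(\beta')^2\le1-\delta$, then $\chi(\beta)\le CR^{1+\epsilon}(\beta'-\beta)^{-C}$.*

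*Proof.* We claim that, for large $r\ge4R$ and $m\ge7$ with $mr$ an integer,
$$b(mr)\ge c\,m^{1-\beta\vartheta_R^2-CR^2/r^2}\min\{b(r),1/m\}. \tag{4}$$
In the middle seventh of $[1,7mr]$ choose $\lfloor m/7\rfloor$ disjoint intervals $I_j$ of length $7r$. Call an edge *long* if its length is in $(r,mr]$. An open long edge is *anchored* if both ends are $R$-connected by other edges of length at most $mr$. Call $I_j$ *exposed* if no anchored edge passes over it and no open long edge has an end within $2r$ of it. By FKG and (2), this has probability at least $c\,m^{-\beta\vartheta_R^2-CR^2/r^2}$.

A self-avoiding crossing of $[1,7mr]$ can jump over $I_j$ only by an anchored edge. So one exposed blocked interval blocks $[1,7mr]$. Reveal all long edges, and all shorter edges meeting the $R$-balls around the ends of the open long ones. This determines the exposed intervals and reveals no open edge touching them. Examined in turn, each is blocked with conditional probability at least $b(r)$. If there are $n\le m$ of them, one is blocked with probability at least $\frac n2\min\{b(r),1/m\}$. This proves (4).

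For (a), choose $R$ and then $m_0$ so that the prefactor in (4) is at least $m^{-\epsilon}$ for $m\in[m_0,2m_0]$ and large $r$. Iteration gives $b(r)\ge c_\epsilon r^{-\epsilon}$.

For (b), work at $\beta'$. For suitable $m_0$, the prefactor is at least $m^{\delta/2}$ when $r\ge C_\delta R$. Starting from (a), iteration gives $b(r)\ge c$ for all $r\ge R_1:=R^{1+\epsilon}$.

Let $r'\ge\max\{4r,R_1\}$. Explore the cluster of $0$ inside $B_r$ and all edges incident to it. Its mean size is at most $\Sigma_r=1+2\sum_{n<r}\vartheta_n$. Outside an event of probability $C\Sigma_r/r'$, no revealed open edge is longer than $r'/2$. In that case, by FKG, with conditional probability at least $c$ both intervals $\pm(r',8r']$ are blocked and no open edge longer than $r'$ meets $B_{8r'}$. Hence
$$\vartheta_{8r'}\le(1-c)\vartheta_r+C\Sigma_r/r' .$$
Taking $r'/r$ close to a large constant, induction gives $\vartheta_n\le(CR_1/n)^\alpha$ for some $\alpha\in(0,\frac12]$.

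Let $P_n=\phi^{\rm free}(|C_0|\ge n)$. Hutchcroft [H] proved, for $q\ge1$ and summable transitive couplings, that the lower right derivative of $\log P_n$ in $\beta$ is at least $cn/\sum_{m\le n}P_m-C$, with locally uniform constants. Integrating from $\beta$ to $\beta'$ gives $P_n(\beta)\le C\exp(-c(\beta'-\beta)(n/R_1)^\alpha)$. Summing over $n$ proves (b). ∎

## 3. Loss of memory at the critical point

Cut $\mathbb Z$ into blocks of $L$ sites. Let $\mathbb G_L$ be the model that keeps only edges within a block or between adjacent blocks. It has all edges of length at most $L$, and none of length $2L$ or more.

On the half-line $(0,\infty)$, a boundary condition is a partition $\xi$ of the sites. Let $\xi_t$ be the partition of $(t,\infty)$ induced by $\xi$ and the open edges with left end at most $t$. This is a monotone Markov chain in $t$.

Put $(\beta_*,\theta_*)=(\beta_c,\theta_c)$ in case (i), and $(\beta_*,\theta_*)=(1,1)$ in case (ii).

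**Proposition 4.** *Take $\beta=\beta_c$ and $\mathbb G_L$ with first block $(0,L]$. The following hold uniformly over partitions $\xi$ of that block. In case (i) the limit is along a suitable sequence $L\to\infty$. In case (ii) it is $J_1\to\infty$ followed by $L\to\infty$.*

*(P1) The law of $\xi_{3L}$ depends on $\xi$ only by $o(1)$ in total variation.*

*(P2) Whp, edges with left end at most $3L$ join at most one class of $\xi_{3L}$ to the first block.*

*(P3) Fix $n$, and suppose $\xi$ wires at most $\sqrt L$ sites. Whp, open edges inside $(0,nL]$ connect a set $\Gamma$ with $|\Gamma\cap I|=\theta_*|I|+o(L)$ for all subintervals $I$. Only $o(L)$ other sites of $(0,nL]$ are $R$-connected, where $R\to\infty$ slowly.*

In case (ii), whp all nearest-neighbour edges in any fixed number of blocks are open. Given this, the other edges in those blocks are independent with probabilities $p_e$. All three statements follow.

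For the rest of this section assume (i), and write $\theta=\theta_c$ and $Q=\beta\theta^2$.

### Giant clusters

Given a scale $r$ and a fixed $\eta>0$, a *giant* of an interval $I$ is a set $\Gamma$, connected by open edges inside $I$ of length at most $\eta r$, such that $|\Gamma\cap I'|\ge\theta|I'|-o(r)$ for all subintervals $I'$.

**Lemma 5.** *There is a set of integers $j$ of density one such that the following holds along the scales $r=2^j$, called good. Fix $\eta>0$. Let $I\subset I^*$ have lengths in $[\eta r,r/\eta]$, and suppose all edges in $I^*$ of length at most $\eta r$ are present. Under any boundary condition, whp $I$ has a giant contained in a giant of $I^*$.*

*Moreover, take $k$ sites of $I$ at distance at least $\eta r$ from each other and from its ends. With probability at least $1-(1-\theta)^k-o(1)$, the giant of $I$ can be chosen to contain one of them.*

*Proof.* The analytic continuation and the boundary free energy used here are ideas from [B1]. A subscript $L$ denotes the model with only the edges of length at most $L$.

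The function $\theta_L(h)$ is holomorphic with positive real part for $\operatorname{Re}h>0$. For $q=1$ it equals $1-\mathbb Ee^{-h|C_0|}$, and for $q=2$ this follows from the Lee–Yang theorem [LY]. By Lemma 2,
$$\theta_L(t/L)\to\theta \tag{5}$$
for $t>2\beta$. By Vitali's theorem, (5) holds for all $t>0$.

Let $F(N)$ refer to a free interval of $N$ sites. By (3) and monotonicity, $d(n)=F(n+1)-F(n)$ increases to a limit $f$. In the field $h=t/L$, (3) and FKG show that the edges longer than $L$ raise $\lim F/N$ by at least $\theta_L(h)^2\sum_{n>L}\beta J_n$. The field changes each limit by at most $h$. Letting $L\to\infty$ and then $t\to0$ gives
$$f-f_L\ge(Q-o(1))/L.$$
In particular $f-d(n)\ge f-f_n\ge(Q-o(1))/n$.

On the other hand, cut a long interval into pieces of length $N$. Since $\phi(x\leftrightarrow y)\le\theta^2+o(1)$ at large distances by (2), we get
$$\sum_{n<N}(f-d(n))=Nf-F(N)\le(Q+o(1))\log N .$$
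Therefore $\sum_{1\le n<N}|f-d(n)-Q/n|=o(\log N)$. Along a density-one set of dyadic scales $r$, this sum restricted to $[\eta r,r/\eta]$ tends to zero for every $\eta$.

For $L<N$ both comparable to such an $r$,
$$\sum_{\substack{1\le x<y\le N\\y-x>L}}K_{xy}\,\phi^{\rm free}_{[1,N]}(x\leftrightarrow y)\ \ge\ F(N)-F_L(N)\ \ge\sum_{n=L}^{N-1}(d(n)-f_L)\ \ge\ Q\Big(\frac NL-1-\log\frac NL\Big)-o(1).$$
The right side equals $\theta^2\sum K_{xy}-o(1)$, with the same range of summation. Hence the average of $\phi^{\rm free}_{[1,N]}(x\leftrightarrow y)$ over all pairs tends to $\theta^2$.

By the density bound, large clusters occupy a fraction at most $\theta+o(1)$ of every macroscopic subinterval. So whp a single cluster has density $\theta+o(1)$ in each of them. This survives conditioning on the absence of edges longer than $\eta r$, an event whose probability is bounded below.

Under the free measure on $I^*$, the density bound forces giants of nested intervals to meet. Around each given site, place an interval of length $\eta r/3$, positioned so that under its free measure the site lies in its giant with probability at least $\theta-o(1)$. These intervals are disjoint, so the measure dominates the product of their free measures. All the events in the statement are increasing, so they extend to every boundary condition. ∎

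### Proof of Proposition 4

Fix a small $\epsilon>0$. Choose large constants $k$, then $D$, then a power of two $m$.

Write $[S]$ for the partition whose only nontrivial class is $S$. Call a pair $\xi^0,\xi^1$ *$r$-close* if
$$[S]\le\xi^0\le\xi^1\le[S\cup(0,r]]$$
for some finite $S$ satisfying two conditions:

- $|S\cap(0,D^2r]|\le\sqrt r$;
- $S\cap(r/D,r]$ contains $k$ sites at mutual distances at least $r/D$.

For such a pair, maximize the probability of $\xi^0_{3Dr}=\xi^1_{3Dr}$ over monotone couplings $\omega^0\le\omega^1$. Let $\psi(r)$ be the infimum of this maximum over $r$-close pairs and translates of $\mathbb G_L$ with $L\ge r$. Closing all edges from $(0,r]$ to $(r,\infty)$ shows that $\psi(r)>0$.

For $r'\le r/m$, call $t\in[Dr,2Dr]$ *admissible* if $|S\cap(t,t+D^2r']|\le\frac12\sqrt{r'}$. By counting, there are at least $n=\lfloor m/(2D)\rfloor$ admissible times spaced $D^2r'$ apart.

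**Claim.** Let $r$ be large and good, $r'=r/m$, and $t$ admissible. In any monotone coupling, the pair $\xi^0_t,\xi^1_t$, shifted by $t$, is $r'$-close with probability at least $1-\epsilon$.

Apply Lemma 5 to the edges of $\omega^0$ of length at most $r'/D$. It gives a giant $\Gamma$ of $(0,t]$ inside a giant $\Gamma^*$ of $(0,D^2r]$. Except with probability $\epsilon/4$, $\Gamma$ meets $S$. Let $S'$ consist of $S\cap(t,\infty)$ and the sites beyond $t$ that have an $\omega^0$-edge to $\Gamma$. Then $[S']\le\xi^0_t$.

On average $O(\log r)$ open edges cross $t$, so whp $S'$ satisfies the first condition. Given the short edges, the remaining edges dominate independent ones of probability $p_e/q$. Each dyadic range of distances from $t$ between $r'/D$ and $r'$ thus receives an edge from $\Gamma$ with probability at least $c$, where $c$ does not depend on $D$. So the second condition fails with probability at most $\epsilon/4$.

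It remains to show that every non-singleton site $y>t+r'$ of $\xi^1_t$ lies in $S'$. Consider edges $xy$ with $x\le t$ and $y>t+r'$. Those with $x\le r$ or $y>D^2r$ have total coupling $O(1/D)$. For fixed $R$, the others with an end within $R$ of $S\cup\{r,t\}$ have total coupling $o(1)$. At a cost of $\epsilon/4$, assume that all these edges are closed.

A non-singleton $y\notin S$ then requires, for some remaining edge $xy$, the event
$$E^1_{xy}=\{xy\in\omega^1,\ x\text{ is $R$-connected in }\omega^1\setminus xy\}.$$
This event contains $E^0_{xy}=\{xy\in\omega^0,\ x\in\Gamma\}$. The conditional edge probabilities and (2) give
$$\begin{aligned}
\mathbb P(E^1_{xy})&\le K_{xy}\big[\vartheta_R/q+(1-1/q)\vartheta_R^2+o(1)\big],\\
\mathbb P(E^0_{xy})&\ge K_{xy}\big[\mathbb P(x\in\Gamma)/q+(1-1/q)\mathbb P(x\in\Gamma,\,y\in\Gamma^*)-o(1)\big].
\end{aligned}$$
The sum of these $K_{xy}$ is bounded, and the giants are equidistributed. Hence $\sum\mathbb P(E^1_{xy}\setminus E^0_{xy})\to0$ as $r\to\infty$ and then $R\to\infty$. This proves the claim.

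Now build a coupling from left to right. At each of the $n$ admissible times, use the optimal scale-$r'$ coupling if the pair is $r'$-close. Keep the chains equal once they meet. The probability $P$ of meeting satisfies $P\ge n\psi(r')(1-\epsilon-P)$. Thus, for large good $r$,
$$\frac1{\psi(r)}\le\frac1{1-\epsilon}\Big(1+\frac1{n\,\psi(r/m)}\Big). \tag{6}$$

We also need to cross stretches of bad scales. For large good $r$ and any large $r'\le r/m$,
$$\psi(r)\ge(r'/r)^C\psi(r'). \tag{7}$$
To see this, fix an admissible $t$ and first couple the edges inside $(0,t]$. With probability at least $1/2$, a giant of $\omega^0$ meets $S$. Then reveal the edges crossing $t$ using common uniform variables. With probability at least $(r'/r)^C$, all those ending beyond $t+r'$ are closed in both copies, and $k$ prescribed, separated subintervals of $(t,t+r']$ of length $cr'$ each receive an edge from the giant. The new pair is then $r'$-close.

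Consider the scales $r=m^i$. By (6), each good scale at least halves $1/\psi$ if its previous value is at least $3$. By (7), the bad scales up to $m^i$ cost a total factor $e^{o(i)}$. So the previous value is below $3$ for infinitely many good scales $r'$. At these scales, (6) gives $\psi(r')\ge1-2\epsilon$.

For such an $r'$, take $L=mr'$, $\xi^0=\xi$ and $\xi^1=[(0,L]]$. The proof of the claim applies with $S=\varnothing$ and $t=2L$, since no edge from the first block crosses $t$. The chains therefore meet by time $3L$ with probability at least $1-3\epsilon$.

Let $\epsilon\to0$ along a diagonal sequence. This gives (P1). It also gives (P2), because the property in (P2) is automatic for the wired chain. Lemma 5 and the density bound give (P3). ∎

## 4. An exact renormalization map

Put $a_*=\sqrt{\beta_*}\,\theta_*\ge1$ and $\kappa=2\sqrt{\beta_*}$. We will choose a large integer $M$, then a large $\Lambda$, then a small neighbourhood of the fixed point. Through Lemma 9, constants $C$ and estimates $O(1/M)$ are uniform in $M$ and $\Lambda$.

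### Kernels

Measure position in a block by the offset $u\in[-\frac12,\frac12]$ from its centre. A *test function* on a block is a power series $f=\sum f_ku^k$ with norm $\|f\|=\sum|f_k|(3/4)^k$. On several blocks, take one series per block and add the norms.

A *kernel* $W$ on $\ell$ consecutive blocks assigns to test functions $f_1,\dots,f_n$, for every $n\ge0$, a complex linear combination of partitions of $\{\mathsf l,\mathsf r,1,\dots,n\}$. It is multilinear and invariant under relabelling. We call $\mathsf l,\mathsf r$ the *legs* and $1,\dots,n$ the *probes*. Partitions in which a probe is a singleton are set to zero. Put
$$\|W\|=\sup_n\ \sup_{\|f_i\|\le1}\kappa^{-n}\,|W(f_1,\dots,f_n)|_{\ell^1}.$$
We also allow kernels with other sets of legs.

The product $WW'$ places two kernels side by side, sums over the assignments of probes to the two factors, and glues and forgets the two middle legs. It satisfies $\|WW'\|\le\|W\|\|W'\|$.

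We need three examples.

- The *sampling kernel* of a random partition of $N$ blocks of $L$ sites has no legs. It is
$$Z_N(f_1,\dots,f_n)=(\sqrt\beta/L)^n\sum_{x_1,\dots,x_n}\prod_if_i(x_i)\ \mathbb E[\text{partition induced on }x_1,\dots,x_n].$$
- The *vacuum* $A=A_a$, on one block, puts both legs and all probes in one class, with coefficient $a^n\prod\int f_i$.
- The *cut* $E_s$ has the same density of probes, but joins those left of the point $s$ to $\mathsf l$ and the others to $\mathsf r$.

*Coarsening* regards $M$ blocks as one *big block*, replacing a test function by $M^{-1}$ times its $M$ restrictions. Each restriction has norm at most $\|f\|$ and is within $O(\|f\|/M)$ of a constant. So coarsening does not increase norms. It maps sampling kernels to sampling kernels, and $A^M$ to $A$.

For blocks $i,j$ at distance $d\ge2$, define an operator $\Delta_{ij}$ as follows. Insert one probe in each block, with joint test function $(d+u'-u)^{-2}$. Apply $\delta-1/q$ to these two probes, and forget them. The result is zero if either probe is a singleton, so this is consistent with our convention. Expanding in powers gives $\|\Delta_{ij}\|\le2\kappa^2(d-\frac32)^{-2}$. These operators commute. Let $\bar J_{ij}=\iint(d+u'-u)^{-2}\,du\,du'$.

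Call $ij$ a *new pair* if $d\ge2$ and the two blocks lie in the same or adjacent big blocks. On sampling kernels, $\exp\sum_{\rm new}\Delta_{ij}$ adds exactly the edges of $\mathbb G_{ML}\setminus\mathbb G_L$, up to normalization.

### The map

Consider formal series $W=\sum_{\ell\ge1}W_\ell$, where $W_\ell$ is a kernel on $\ell$ blocks, with norm $\sum\Lambda^\ell\|W_\ell\|$. We normalize the probe-free coefficient of $\{\mathsf l,\mathsf r\}$ in $W_1$ to be $1$. Let $a$ be the coefficient of $\{\mathsf l,\mathsf r,1\}$ in $W_1(1)$, and write $W=A_a+w$.

Let $Z_N$ be the sampling kernels of a model on free intervals. We say that $W$ *represents* the model if
$$\sum_Nz_NZ_N=H+G(1-W)^{-1}G' \tag{8}$$
for series $H,G,G'$ of finite norm and numbers $z_N>0$ such that $\sum z_N\zeta^N$ has radius of convergence less than $\Lambda$.

Let $W(\zeta)$ be the generating function of the total probe-free weights. For small $w$, Rouché's theorem shows that $1-W(\zeta)$ has exactly one zero $\zeta_0$ in $|\zeta|<\Lambda$, and it is close to $1$. The last condition thus says that $z_N\sim c\,\zeta_0^{-N}$ with $c>0$.

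**Lemma 6.** *Near $A_{a_*}$ there is a holomorphic map $\mathcal R$ fixing every $A_a$, such that if a real $W$ represents $\mathbb G_L$, then $\mathcal RW$ represents $\mathbb G_{ML}$.*

*Proof.* Expand (8) using $W=A+w$. A term is a configuration of disjoint *polymers* $w_\ell$ in the vacuum, between two boundary polymers. We regard $H$ as a single boundary polymer. Mark the first and last big blocks and every big block met by a polymer. A *run* is a maximal interval of marked big blocks.

Apply $\exp\sum_{\rm new}\Delta_{ij}^\circ$, where $\Delta^\circ_{ij}=\Delta_{ij}-a^2(1-1/q)\bar J_{ij}$. If both $i$ and $j$ lie in unmarked big blocks, $\Delta^\circ_{ij}$ acts as zero. Every other new pair meets exactly one run. A probe in a neighbouring unmarked big block simply joins a leg of that run, with weight $a\int f$. Since legs are cut vertices, connectivity within a run is decided within the run. The result therefore factorizes over runs.

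Let $\tilde w$ be the sum of the resulting coarsened kernels over all configurations forming one interior run. Attach to each run, except the last, the unmarked big block that follows it. This gives (8) on big blocks with $\tilde W=A+\tilde wA$.

A polymer of length $\ell$ meets at most $\ell/M+2$ big blocks. It has at most $2M$ positions given its predecessor in the run. The exponential costs at most $e^{CM}$ per big block. For large $\Lambda$, the part of $\tilde w$ with $n$ polymers thus has norm at most $(C_{M,\Lambda}\|w\|)^n$, even with $2\Lambda$ in place of $\Lambda$. This proves holomorphy. The same estimate shows that the new boundary series have finite norm.

Let $c$ be the probe-free coefficient of $\{\mathsf l,\mathsf r\}$ in $\tilde w_2$. Define $W'$ by $1-W'=(1-\tilde w-cA)(1-\tilde W)$, so that
$$W'=A+\tilde w+c(A-A^2)+O(\|w\|^2). \tag{9}$$
Replacing $\tilde W$ by $W'$ in (8) only changes $G'$. Finally, multiply each $W'_\ell$ by $\lambda^\ell$, with $\lambda$ near $1$ chosen to restore the normalization. This defines $\mathcal RW$.

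Adding edges does not decrease total mass, so the new weights satisfy $z_N'\ge e^{-CMN}z_{MN}$. The radius condition therefore persists for large $\Lambda$. ∎

The same proof applies to random partitions of a continuous interval, and to polymers allowed to start only at the beginning of a big block. Multiplying the new couplings by $\sigma$ gives a map $\mathcal R_\sigma$ that is jointly holomorphic for $\sigma$ near $1$.

### Entering the domain of the map

**Lemma 7.** *Every neighbourhood of $A_{a_*}$ contains a curve $W(\beta)$, analytic for $\beta$ near $\beta_c$, that represents $\mathbb G_{L_0}$ for some large $L_0$. In case (ii), this holds for all sufficiently large $J_1$.*

*Proof.* Take $L$ from Proposition 4, and group the blocks into big blocks. The *state* $s$ at the start of a big block is the set of sites hit by open edges from the left, partitioned by connectivity through earlier edges. Give $s$ one leg for each class.

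Let $\mathsf P(s,s')$ be the sampling kernel of one big block under the half-line measure started from $s$, restricted to exit state $s'$. It records the partition of the probes and of the legs of $s$ and $s'$ induced by edges with left end in that big block. For such matrices, extend the norm by summing over $s'$ and maximizing over $s$. Then $\|\mathsf P\|\le1$.

There are finitely many reachable states, and each leads to the empty state with positive probability. By Perron–Frobenius, $\mathsf P$ is analytic in $\beta$, and $\mathsf P^N(\varnothing,\varnothing)$ is the free sampling kernel times a number with a positive limit.

Define two probe-free kernels at $\beta_c$.

- $\iota(s)$ is the law of the partition of the legs of $s$ induced by edges starting in blocks $1,2,3$, with the classes reaching block $4$ joined to $\mathsf r$.
- $\rho$ is the law of the exit state, starting from $\varnothing$, with the legs connected to block $M-2$ joined to $\mathsf l$.

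Call a state *sparse* if it has at most $\sqrt L$ sites. We claim that the sparse rows of
$$\mathsf D=\mathsf P-\iota A_{a_*}^M\rho$$
have norm $o(1)$.

Terms with $n$ probes contribute at most $2(2/3)^n$, so we may fix $n$. By (P3), up to $o(1)$, each probe either falls in $\Gamma$ or is a singleton. Test functions of norm one are equicontinuous, so the probes in $\Gamma$ carry the coefficient $a_*^n\prod\int f_i+o(1)$.

Whp $\Gamma$ has an open edge into the next big block, since its total coupling to it diverges. Apply (P2) to the first three and to the last three blocks. It shows that whp the legs connected to $\Gamma$ are exactly those joined to $\mathsf r$ in $\iota$ and to $\mathsf l$ in $\rho$. The other entering legs are fully resolved in blocks $1,2,3$. Finally, by (P1) in blocks $4,5,6$, the exit data have conditional law $\rho+o(1)$ given the first three blocks. This proves the claim.

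From any state, the exit state has $O(\log L)$ sites on average, so it is sparse whp. Hence $\|\mathsf D\|\le2$, $\|\mathsf D^2\|\to0$ and $\|\rho\mathsf D\|\to0$. Applying (P3) to two big blocks shows that $\rho\iota$ tends to the identity partition $\{\mathsf l,\mathsf r\}$.

The resolvent identity for $(1-\mathsf P)^{-1}$ now gives the form (8), with central series
$$A_{a_*}^M\,\rho\,(1-\mathsf D)^{-1}\iota=A_{a_*}^M+o(1)$$
in the norm with weight $\Lambda$. Apply the construction of Lemma 6 to these aligned polymers, and put $L_0=ML$. Keeping $\iota$ and $\rho$ fixed as $\beta$ varies gives an analytic curve. ∎

### Observables

For the infinite-volume model represented by $W$, define:

- $\tau_j$, equal to $\beta$ times the probability that uniform sites of blocks $0$ and $j$ are connected;
- the mass $\mu=-\lim j^{-1}\log\tau_j$;
- $\mathcal M$, equal to $\sqrt\beta$ times the probability that a uniform site of a block is connected to $\mathfrak g$, in a field with $1\le hL\le2M$.

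**Lemma 8.** *These are holomorphic functions of $W$ near $A_{a_*}$. The last also depends on $\mathsf h=hL/\sqrt\beta$, with uniform bounds. For $W=A_a+\epsilon\int\gamma(s)E_s\,ds$,*
$$\tau_j=a^2\Big(1-j\epsilon\int\gamma\Big)+O(\epsilon^2),\qquad \mu=\epsilon\int\gamma+O(\epsilon^2),\qquad \mathcal M=a+O(\epsilon^2).$$

*Proof.* Put the probes in the middle of (8) and let both ends recede. The boundary factors at the pole $\zeta_0$ cancel against the normalization. What remains is a geometrically convergent series in $W$.

Two probes in different factors can be connected only if every factor between them joins its legs. Let $W^{\rm th}(\zeta)$ be the generating function of the probe-free weights with joined legs. Then $\mu=\log(\zeta_1/\zeta_0)$, where $\zeta_1$ is the zero of $1-W^{\rm th}(\zeta)$ near $1$.

In a field, insert ghost edges by probes, as in the definition of $\Delta_{ij}$. This costs at most $e^{CM}$ per block. Read the factors from left to right, remembering whether the current leg is joined to $\mathfrak g$. Then (8) becomes a renewal equation for $2\times2$ matrices.

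The vacuum matrix has eigenvalues $e^{a\mathsf h(1-1/q)}$ and $e^{-a\mathsf h/q}<1$. The pole coming from the first is present, because the field does not decrease total mass. After the observed probe, one further memory state is needed: the probe is joined to the leg but not yet to $\mathfrak g$. Its vacuum eigenvalue is again $e^{-a\mathsf h/q}$. So the leading pole is simple and isolated, and $\mathcal M$ is holomorphic.

First-order terms contain one cut. It separates two probes exactly when it lies between them. In a field, both resulting half-lines remain connected to $\mathfrak g$. This gives the three expansions. ∎

## 5. The flow

For unit blocks on $\mathbb R$, let $n(s)$ be the integral of $(t'-t)^{-2}$ over pairs $t<s<t'$ in adjacent blocks with $t'-t>1$. Put $g=e^{1-n}$, which is positive, periodic and Lipschitz, and let $\bar g=\int_0^1g$.

The edges added in $k$ steps that pass over $s$ have total mass $V_k(s)=k\log M+n(s/M^k)-n(s)$. Thus
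$$g(s)e^{-V_k(s)}=M^{-k}g(s/M^k). \tag{10}$$
Put $Y_a=q\int_0^1g(s)^{a^2}E_s\,ds$. Write $\mathcal R(A_a+w)=A_{a'}+w'$, with $w'=\mathcal L_aw+O(\|w\|^2)$.

**Lemma 9.** *We have $\mathcal L_aY_a=M^{1-a^2}Y_a$, and the perturbation $Y_a$ does not move $a$ at first order. For large $M$ and $\Lambda$:*

- *if $a_*>1$, then $\mathcal L_{a_*}$ has spectral radius less than $1$;*
- *if $a_*=1$, then $1$ is a simple eigenvalue of $\mathcal L_1$, and the rest of the spectrum has modulus at most $1/4$.*

*Proof.* A new pair in the vacuum on opposite sides of a polymer acts by $a^2\bar J_{ij}(\delta_{\mathsf{lr}}-1)$. The same calculation shows that a cut at $s$ becomes $e^{-a^2V_1(s)}E_{s/M}$ plus a multiple of $A$. Normalization removes that multiple, and (10) gives the first statement.

Call a kernel *through* if all its partitions join $\mathsf l$ to $\mathsf r$. By (9), $\mathcal L$ never increases length and preserves through kernels. So it is block triangular, and it suffices to examine five diagonal blocks.

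After coarsening, each probe that falls in a polymer of length $1$ or $2$ costs $O(1/M)$. Choosing such probes among $n$ costs a polynomial in $n$, which is absorbed because $a+2\kappa/M\le3\kappa/4$. The operators $\Delta^\circ_{ij}$ with one block in the polymer have total norm at most $C$. Their sum depends on the polymer's position only by $O(1/M)$.

1. *Lengths $\ell\ge3$, modulo shorter lengths.* The new length is at most $2\ell/3$, so the norm tends to $0$ as $\Lambda\to\infty$.

2. *Length 2, through.* Only one position straddles two big blocks. The term $-cA^2$ in (9) removes the probe-free part. The norm is $O(1/M)$.

3. *Length 2, modulo through kernels.* There is again one position. The vacuum pairs contribute $e^{-a^2(\log M+O(1))}$. The norm is at most $CM^{-a^2}$.

4. *Length 1, through.* After adding edges, write the polymer at position $j$ as $c_jA+d_j\partial_aA+w_j$, where $w_j$ vanishes with no probe and with one constant probe. The first term is removed by normalization. Since $d_j=d+O(1/M)$, the second terms sum to $d\,\partial_aA+O(1/M)$, and $d\,\partial_aA$ only changes $a$. Each $w_j$ needs two probes or the nonconstant part of one, so contributes $O(M^{-2})$. The norm is $O(1/M)$.

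5. *Length 1, modulo through kernels.* Each of the $M$ positions carries a factor of order $M^{-a^2}$. Up to relative error $O(1/M)$, only the probe-free coefficient after adding edges survives, and this linear functional does not depend on position. The block is therefore $M^{1-a^2}(P+O(1/M))$, where $P$ has rank one and $\|P\|\le C$.

If $a>1$, all five blocks are small. If $a=1$, the spectrum of the last block outside radius $1/4$ consists of the zeros of a holomorphic function $\lambda-\operatorname{tr}P+O(1/M)$. By Rouché's theorem there is at most one, and $Y_1$ shows that it equals $1$. ∎

Now suppose $a_*=1$. Decompose $w=yY_a+z$ spectrally, identifying the complementary subspaces analytically as $a$ varies. At first order, $a'=a+\varphi_a(z)$ for a linear functional $\varphi_a$. Define
$$x=\big(a+\varphi_a((1-\mathcal L_a)^{-1}z)\big)^2-1,$$
so that $x'=x+O(\|w\|^2)$. Choose an equivalent norm on $z$ in which $\mathcal L_1$ contracts by $1/3$. Put $T=\log M$.

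**Proposition 10.** *With $\mathcal E=|y|(|x|+|y|)^2+\|z\|(|y|+\|z\|)$,*
$$\begin{aligned}
x'&=x-2qTy^2+O\big(y^2(|x|+|y|)+\|z\|(|y|+\|z\|)\big),\\
y'&=y-Txy+(q-2)Ty^2+O(\mathcal E),\\
\|z'\|&\le\tfrac12\|z\|+Cy^2 .
\end{aligned} \tag{11}$$

To second order, these are Cardy's equations [C].

*Proof.* Holomorphy and Lemma 9 give (11) with unknown coefficients $-\alpha$ and $\gamma$ for $y^2$ in the first two lines. Start from $A_1+\epsilon Y_1$. By Lemma 8, the coefficient of $\epsilon^2$ in $1-\tau_j$ after $k$ steps is
$$k(\alpha+jq\bar g\gamma)+O(1). \tag{12}$$

We compute it directly for $j=3,4$. Put $\ell=M^k$ and $V=V_k$. The represented model lives on $\mathbb R$. It has cuts of fugacity $\epsilon g(s)\,ds$, at most one per unit block, Poisson edges from the $k$ steps, and weight $q$ per cluster. One cut has relative weight $1+(q-1)e^{-V(s)}$, of which $qe^{-V(s)}$ is disconnected.

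Two cuts $s<t$ divide the line into three parts. Let $m_1,m_2,m_3$ be the edge masses between left and middle, middle and right, and left and right. Then $V(s)=m_1+m_3$ and $V(t)=m_2+m_3$. The weights of disconnection are
$$\begin{aligned}
\text{left from right:}\quad& qe^{-V(s)}+qe^{-V(t)}+q(q-2)e^{-m_1-m_2-m_3},\\
\text{middle from right:}\quad& qe^{-V(t)}+qe^{-m_1-m_2}+q(q-2)e^{-m_1-m_2-m_3}.
\end{aligned}$$

Let $p<p'$ be the two observed points. Division by the partition function cancels the terms $qe^{-V}$, leaving multiples of $e^{-V(s)-V(t)}=O(\ell^{-2})$. If one cut is outside $[p,p']$ and $r=t-s>2\ell$, then $m_3=0$ and the whole contribution cancels. Pairs with $r<2$ contribute $O(1)$.

For $2\le r\le5\ell$, integration gives $m_1+m_2=2\log r+2-n(s)-n(t)+O(r/\ell)$. Together with (10), this yields
$$g(s)g(t)e^{-m_1-m_2}=\frac{1+O(r/\ell)}{r^2},\qquad
g(s)g(t)e^{-m_1-m_2-m_3}=\frac{g(s/\ell)}{\ell r}\big(1+O(r/\ell)\big).$$
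Pairs surrounding $p$ or $p'$ therefore contribute $2q\log\ell+O(1)$. Pairs between them contribute $q(q-2)\log\ell\int_{p/\ell}^{p'/\ell}g+O(1)$.

Averaging over $p$ and $p'$ gives $kT(2q+jq(q-2)\bar g)+O(1)$. Comparison with (12) for the two values of $j$ gives $\alpha=2qT$ and $\gamma=(q-2)T$. ∎

## 6. Proof of Theorem 1

Let $W^{(k)}=\mathcal R^kW(\beta)$ and $L_k=M^kL_0$. While the orbit stays in the domain, Lemmas 2(a) and 8 give, for $1\le hL_k\le M$,
$$\beta\,\theta(\beta,h)^2=a_k^2+O(\|W^{(k)}-A_{a_k}\|).$$
When $a_*=1$, they give the sharper estimate
$$\beta\,\theta(\beta,h)^2=1+x_k+O(y_k^2+\|z_k\|). \tag{13}$$
In particular, if the orbit converges to $A_a$, then $\beta\theta(\beta)^2=a^2$.

### Step 1: the jump

At a fixed point $A_a$ in the domain with $a>1$, the line of fixed points is attracting, by Lemma 9. If the critical orbit converged to such a point, then the orbits for all nearby $\beta$ would converge to nearby points. This would give $\theta>0$ below $\beta_c$, which is impossible. By Lemma 7, it follows that $a_*=1$.

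Fix a small $\epsilon_0$, work in the region $|x|,|y|,\|z\|\le\epsilon_0$, and start much closer to the origin. While $\|z\|>\epsilon_0|y|$, (11) shows that $z$, and hence $y$, is geometrically small, and $x$ barely moves.

Once $y\ne0$ and $r=\|z\|/|y|\le\epsilon_0$, we have $r'\le\frac23r+C|y|$. So
$$\varrho=|x|+|y|+r$$
remains $O(\epsilon_0)$. Lemma 8 gives $0\le\mu=q\bar g\,y(1+O(\varrho))$, so $y>0$.

At $\beta_c$, (1) and (13) then give $x\ge-y/2$. By (11), $x+y$ decreases by at least $Ty^2$ per step. Since $x+y\ge y/2$, the orbit stays near the origin and $\sum y_k^2<\infty$.

In every case the critical orbit converges to $(x_\infty,0,0)$, with $x_\infty=\beta_c\theta_c^2-1\ge0$. We have excluded $x_\infty>0$. This proves (a).

### Step 2: the critical orbit

Blocked intervals of length $14L_k$ disconnect $\mathbb G_{L_k}$. By Lemma 3(a),
$$\mu(W^{(k)})\ge b(2L_k)/14\ge e^{-o(k)}.$$
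So the convergence is not geometric, and eventually $y>0$ and $\varrho\to0$.

Put $u=x-qy$ and $v=x+2y$. Then (11) becomes
$$u'=u+qTyu+O\big(\varrho y(|u|+|v|)\big),\qquad v'=v-2Tyv+O\big(\varrho y(|u|+|v|)\big). \tag{14}$$
On the critical orbit, $v\asymp|x|+y$ and $v$ decreases. Let $\bar\varrho_k=\sup_{j\ge k}\varrho_j$. If $|u_k|>C\bar\varrho_kv_k$, then $|u|$ would increase forever, contradicting convergence to $0$.

Hence $1/v_{k+1}-1/v_k=2T/(q+2)+O(\bar\varrho_k)$. This gives $v_k\asymp1/k$, then $\bar\varrho_k=O(1/k)$, and finally
$$v_k=\frac{q+2}{2Tk}+O\Big(\frac{\log k}{k^2}\Big),\qquad |u_k|+\|z_k\|=O(k^{-2}). \tag{15}$$
Thus $x_k\sim q/(2Tk)$. In (13) we have $Tk=\log(1/h)+O(1)$, and (d) follows.

### Step 3: transversality

For a tangent vector along the critical orbit, put
$$U=\delta u,\qquad V=\delta v-\frac{2\,\delta u}{q+4},\qquad N=\max\{|V|,\sqrt k\,\|\delta z\|\}.$$
Differentiating the holomorphic map and using (15) gives, for large $k$,
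$$\begin{aligned}
U'&=\Big(1+\frac q{2k}\Big)U+O\big(k^{-3/2}(|U|+N)\big),\\
V'&=\Big(1-\frac2k\Big)V+O\big(k^{-3/2}(|U|+N)\big),\\
\sqrt{k+1}\,\|\delta z'\|&\le\tfrac23N+O\big(k^{-1/2}(|U|+N)\big).
\end{aligned} \tag{16}$$
The cone $|U|>N$ is invariant for large $k$. If it is never entered, the tangent vector is $O(k^{-2})$. If it is entered, then $U\sim c_0k^{q/2}$ with $c_0\ne0$, and $N=o(|U|)$. In that case $\delta y\sim-U/(q+4)$.

Apply this to the derivative in $\beta$. The mass is nonincreasing in every coupling. Raising all couplings therefore lowers it at least as much as raising only those of the last step:
$$-\beta\,\partial_\beta\mu(W^{(k+1)})\ge-\partial_\sigma\mu(\mathcal R_\sigma W^{(k)})\big|_{\sigma=1}
=qy_k\int_0^MV_1\,g\,e^{-V_1}\,ds+O(k^{-2})\ge\frac ck .$$
This excludes the first alternative. In the second, $\partial_\beta\mu\sim q\bar g\,\delta y$, so $c_0>0$.

### Step 4: the near-critical orbit

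Let $\beta=\beta_c+t$, with $t$ small and of either sign. Fix a small $\eta>0$ and put $k_1=\lfloor(\eta/|t|)^\nu\rfloor$. Note that $1/\nu=1+q/2$.

At a large fixed index, the difference from the critical orbit is $t$ times the tangent vector, plus $o(t)$. The difference obeys (16) with additional quadratic errors. While $k|U|\le C\eta$, these errors preserve the cone and change $U$ by a total factor $\exp O(\sum|U|)$. By induction up to $k_1$, this factor is $1+O(\eta)$. Hence, at $k_1$ and for small $t$,
$$u=c_0\,t\,k_1^{q/2}(1+O(\eta)),\qquad v=\frac{q+2}{2Tk_1}(1+O(\eta)),\qquad \varrho=o(1).$$
In particular,
$$I:=uv^{q/2}=c_1t\,(1+O(\eta)),\qquad c_1=c_0\Big(\frac{q+2}{2T}\Big)^{q/2}>0.$$

Multiply $u$ and $v$ by $k_1$, and divide the time $Tk$ by $k_1$. Then (14) is an Euler scheme, with vanishing step and relative error, for
$$\dot u=qyu,\qquad \dot v=-2yv,\qquad y=\frac{v-u}{q+2}. \tag{17}$$
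It converges to the solution on compact time intervals before blow-up. The system (17) conserves $I$.

*Suppose $t>0$.* The solution tends to $y=0$ and $x=I^\nu$. So the discrete orbit reaches $y\le\eta x$, with $x=I^\nu(1+O(\eta))$. From then on, (11) gives $y'\le(1-Tx/2)y$, and the remaining change in $x$ is $O(\eta^2x)$. Letting $t\to0$ and then $\eta\to0$ gives
$$\beta\theta(\beta)^2-1\sim(c_1t)^\nu .$$
Since $\nu<1$, this proves (b) with $c_J=c_1^\nu$.

*Suppose $t<0$.* The solution blows up, with $x/y\to-2$. The total time along its level curve is
$$\frac{q+2}2\int_0^\infty\frac{v^{q/2-1}\,dv}{v^{1+q/2}+|I|}=\frac{\pi}{\sin\pi\nu}\,|I|^{-\nu}.$$
Both $Tk_1$ and the part of this integral before our starting point are $O(\eta^\nu|t|^{-\nu})$.

Shortly before blow-up, the discrete orbit satisfies $|x/y+2|\le\frac12$ and $y\ge|t|^\nu/\eta$. For $s=x/y$ in this range, (11) gives
$$s'-s=Ty\big[(s-q)(s+2)+O(\varrho)\big],\qquad \frac1{y'}\le\frac1y-\frac T4 .$$
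So the range is invariant, and $y$ reaches $\epsilon_0/10$ within $O(\eta|t|^{-\nu})$ further steps. Let $k_*$ be the index at which it does. Letting $\eta\to0$ gives
$$\log L_{k_*}\sim\frac{\pi}{c_J\sin\pi\nu}\,|t|^{-\nu}. \tag{18}$$

At $k_*$, $\tau_3$ is close to $1$, so $\chi(\beta)\ge cL_{k_*}$. This is the lower bound in (c).

For the upper bound, $x\le-\frac32y$ at $k_*$, so (13) gives $\beta\theta(\beta,1/L_{k_*})^2\le1-\epsilon_0/10$. By Lemma 2(b),
$$\beta\vartheta_R^2\le1-\epsilon_0/20\qquad\text{for }R=\lceil L_{k_*}\log^2L_{k_*}\rceil.$$
Use this at $\beta'=\beta_c-(1-\epsilon)|t|$ in Lemma 3(b). It gives
$$\log\chi(\beta_c-|t|)\le(1+\epsilon+o(1))\log L_{k_*(\beta')}+O_\epsilon\big(\log(1/|t|)\big).$$
By (18), letting $\epsilon\to0$ proves (c). ∎
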